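\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bd}{\partial_\infty}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\title[Boundary dynamics of Euclidean polyhedra]{Boundary dynamics of Euclidean polyhedra: the Closing Lemma and rank rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a group $\Gamma$ acting geometrically on a normal piecewise Euclidean CAT(0) complex $X$ of any dimension. We show that $\Gamma$ acts minimally on the visual boundary unless $X$ is a product or a Euclidean building. This proves the Closing Lemma conjectured by Ballmann and Buyalo for these complexes: if $X$ contains a rank one geodesic, then $\Gamma$ contains a rank one isometry. We deduce rank rigidity for piecewise Euclidean $4$-manifolds, and in every dimension under a condition on the links. The main tool is an equivariant barycenter attached to a closed invariant subset of the boundary.
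\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about rank one isometries of nonpositively curved polyhedra. A geodesic line in a CAT(0) space has \emph{rank one} if it bounds no flat half-plane, and an isometry has rank one if it has such an axis. The Rank Rigidity Conjecture concerns a group acting geometrically on a geodesically complete CAT(0) space. It predicts that the group contains a rank one isometry unless the space is a product, a symmetric space of higher rank or a Euclidean building. Ballmann and Buyalo \cite{BBu} divided it into two conjectures. The first, the \emph{Closing Lemma}, asserts that a rank one geodesic gives rise to a rank one isometry. The second describes the spaces without rank one geodesics.

Our approach has some resemblance to the work of Ciobotaru and Le Bars \cite{CLB} on affine buildings. They study the closed invariant subsets of the boundary with two devices: an equivariant barycenter, obtained from convex functions attached to data at infinity, and regular isometries, which carry a given configuration to a prescribed place. In a building, regular isometries are available from the start and yield minimality. Here their existence is the question, so we first prove minimality by means of a barycenter, and then use minimality to move configurations.

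\subsection{Normal complexes and their boundaries}

A \emph{Euclidean complex} is a connected, locally finite simplicial complex with a piecewise Euclidean metric and finitely many isometry types of simplices. An $n$-dimensional one is \emph{normal} if every simplex lies in an $n$-simplex, every $(n-1)$-simplex lies in at least two $n$-simplices, and every simplex of dimension at most $n-2$ has connected link. It is a \emph{normal pseudomanifold} if, in addition, every $(n-1)$-simplex lies in exactly two $n$-simplices. Triangulated manifolds and Euclidean buildings are normal.

Throughout, $X$ is a normal CAT(0) Euclidean complex of dimension $n\geq 2$, and $\Gamma$ acts on $X$ properly and cocompactly by simplicial isometries. We write $\bd X$ for the visual boundary with the cone topology. By a \emph{product} we mean a metric product of two unbounded spaces.

\begin{thm}[Minimality]\label{thm:minimal}
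If $X$ is neither a product nor a Euclidean building, then $\Gamma$ acts minimally on $\bd X$.
\end{thm}

Minimality is known to follow from the existence of a rank one isometry \cite{BBu}. The point of Theorem~\ref{thm:minimal} is that no such isometry is assumed.

\subsection{The Closing Lemma}

Our main application is the following.

\begin{thm}[Closing Lemma]\label{thm:closing}
If $X$ contains a rank one geodesic, in particular if its Tits boundary has diameter greater than $\pi$, then $\Gamma$ contains a rank one isometry.
\end{thm}

For Riemannian manifolds the Closing Lemma follows from Poincar\'e recurrence, see \cite{Bal}. For singular spaces it was known in dimension two \cite{BB95}, for three-dimensional Euclidean polyhedra \cite{BB00}, for cube complexes \cite{CS} and for buildings \cite{CF}. It also holds when the Tits diameter exceeds $3\pi/2$ \cite{BBu,GS}, and for spaces without $3$-flats \cite{St3}. To our knowledge it was open for Euclidean polyhedra in every dimension $n\geq4$, even for manifolds.

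\begin{cor}
Suppose that the link of some vertex of $X$ has diameter greater than $\pi$. Then $\Gamma$ contains a rank one isometry, and is acylindrically hyperbolic.
\end{cor}

\begin{proof}
Take a line through this vertex whose two directions are at distance greater than $\pi$ in the link. A flat half-plane along it would join these directions by a path of length $\pi$. So the line has rank one, and Theorem~\ref{thm:closing} applies. Since $X$ is geodesically complete and $n\geq2$, the group $\Gamma$ is not virtually cyclic, and the last assertion follows from \cite{Sis}.
\end{proof}

The Liouville measure of a polyhedron, introduced in \cite{BB95}, only sees geodesics that avoid the skeleton of codimension two. It gives no recurrence for geodesics that turn on this skeleton, and this is the difficulty in Theorems~\ref{thm:minimal} and~\ref{thm:closing}. Given a closed invariant set $K\subseteq\bd X$, we consider at each point the convex hull of the directions towards $K$. The Liouville measure shows that this convex body is parallel. At a face of codimension two, it is either rotationally symmetric or displaced to one side. We exclude the second case by computing the flux of its barycenter. Rotational symmetry then makes the body a round ball, which forces $K=\bd X$.

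\subsection{Rank rigidity}

Rank rigidity for Riemannian manifolds is due to Ballmann \cite{Bal85} and Burns--Spatzier \cite{BS}. For Euclidean polyhedra it is known up to dimension three \cite{BB95,BB00}. Stadler \cite{St1,St2} has treated spaces of higher rank that contain a suitable periodic flat. We reach the next dimension for manifolds, with no assumption on flats.

\begin{thm}[Rank rigidity in dimension four]\label{thm:four}
Let $X$ be a four-dimensional normal pseudomanifold. Then $X$ is a product, or $\Gamma$ contains a rank one isometry.
\end{thm}

In higher dimensions we need a local hypothesis. Each tangent cone of $X$ is a product of irreducible cones. We call such a factor \emph{wild} if it has a face of codimension two whose link has diameter greater than $\pi$.

\begin{thm}[Rank rigidity in all dimensions]\label{thm:rank}
Suppose that $X$ has no wild factor, or that some wild factor of maximal dimension is the cone over a space of diameter greater than $\pi$. Then $X$ is a product or a Euclidean building, or $\Gamma$ contains a rank one isometry.
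\end{thm}

The hypothesis holds, for instance, when all wild factors are two-dimensional. This covers Euclidean cone manifolds whose singular locus has orthogonal normal crossings.

\subsection{Further developments}

We do not settle the two conjectures in full. Complexes with disconnected links and non-polyhedral spaces are not treated. Moreover the hypothesis of Theorem~\ref{thm:rank} is a real restriction, because the hemispherexes of \cite{BB99} give wild cones over spaces of diameter $\pi$. Such links are the only remaining obstacle to rank rigidity for normal complexes.

\section{Euclidean complexes}

We refer to \cite{BH} for the general theory of CAT(0) spaces.

\subsection{Links and tangent cones}

Simplices of dimension $n$, $n-1$ and $n-2$ are called \emph{chambers}, \emph{panels} and \emph{ridges}. The \emph{degree} of a panel is the number of chambers containing it, and a panel is \emph{thick} if its degree is at least $3$. Normality implies that $X$ is geodesically complete \cite[II.5.10]{BH}, and that $X$ and the stars of its simplices are connected by galleries.

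For a simplex $\sigma$, let $T\sigma$ be its tangent vector space, $L_\sigma$ its link with the path metric, and $N_\sigma$ the Euclidean cone over $L_\sigma$. An interior point $x$ of $\sigma$ has a neighborhood isometric to a neighborhood of the origin in the tangent cone $T_xX=T\sigma\times N_\sigma$. Let $a\in T\sigma$, $\rho>0$ and $p,q\in L_\sigma$. A broken line through $x$ with incoming velocity $a-\rho p$ and outgoing velocity $a+\rho q$ is a geodesic if and only if $d(p,q)\geq\pi$.

The link of a ridge is a finite connected graph without leaves, whose cycles have length at least $2\pi$. A ridge has \emph{excess} if its link has diameter greater than $\pi$.

\begin{thm}[Charney--Lytchak \cite{CL}]\label{thm:CL}
A normal CAT(0) Euclidean complex of dimension at least two in which no ridge has excess is a Euclidean building.
\end{thm}

\subsection{Parallel transport}

Let $c\neq c'$ be chambers sharing a panel $\varphi$. The \emph{unfolding} $Tc\to Tc'$ is the linear isometry that fixes $T\varphi$ and sends the outer normal of $c$ to the inner normal of $c'$. Composing unfoldings defines parallel transport along galleries. Transport along a closed gallery is called a \emph{holonomy}. If $\varphi$ is thick, going through three of its chambers shows that the reflection in $T\varphi$ is a holonomy. The use of holonomy in this context goes back to \cite{Bal85,BB00}.

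\subsection{Double counting}

Let $f$ be a $\Gamma$-invariant function of pairs $\sigma\subset\tau$ of simplices of two fixed dimensions. Then
\begin{equation}\label{eq:count}
\sum_{\tau \bmod \Gamma}\frac1{|\Gamma_\tau|}\sum_{\sigma\subset\tau}f(\sigma,\tau)=\sum_{\sigma\bmod\Gamma}\frac1{|\Gamma_\sigma|}\sum_{\tau\supset\sigma}f(\sigma,\tau).
\end{equation}

\section{Holonomy and splitting}

In this section we show how the holonomy detects products.

\subsection{The canonical decomposition}

Let $Y$ be either $X$ or one of the cones $N_\sigma$, regarded as a complex whose cells are simplicial cones. Fix a chamber $c$ of $Y$. Let $\cD$ be the family of subspaces of $Tc$ obtained by transporting, along all galleries, the normal lines of thick panels and the normal planes of ridges with excess. Non-orthogonality generates an equivalence relation on $\cD$. The spans $V_1,\dots,V_m$ of its classes and their common orthogonal complement $V_0$ give an orthogonal decomposition
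\[Tc=V_0\oplus V_1\oplus\dots\oplus V_m.\]
Its non-zero terms are called \emph{summands}. Parallel transport sends summands to summands.

\begin{prop}\label{prop:split}
There is a splitting $Y=\R^{\dim V_0}\times Y_1\times\dots\times Y_m$ whose factors are tangent to the summands in every chamber.
\end{prop}

\begin{proof}
We treat the cones by induction on their dimension $d$, and then $X$. The case $d=1$ is clear. Let $d=2$. If the link has diameter greater than $\pi$, there is a single summand. Otherwise the link is a circle of length $2\pi$ or a thick generalized $l$-gon with edges of length $\pi/l$ \cite[\S6]{BB95}. The circle gives a plane. For $l=1,2$ the cone is a product of two trees, and for $l\geq3$ there is a single summand.

Now let $Y$ be a cone of dimension $d\geq3$ and put $Y^\circ=Y\setminus\{0\}$, or let $Y=Y^\circ=X$. For $x\in Y^\circ$, induction gives $T_xY=E\times Z_1\times\dots\times Z_r$ with $E$ Euclidean. The tangent space of each $Z_j$ is spanned by equivalent members of $\cD$, so it lies in one summand of $Y$. Hence each summand $U$ is the sum of some of these tangent spaces and a subspace of $E$. It follows that a neighborhood of $x$ is a product of two factors, tangent to $U$ and to $U^\perp$. We call the fibers tangent to $U$ \emph{plaques}. For $U=V_0$ they are Euclidean. These product neighborhoods have uniform size on $X$, and also on a cone outside any ball about the origin.

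If $V_0$ is the only summand, then $Y^\circ$ is a flat manifold, so $Y$ is Euclidean. In the case of a cone this uses that a CAT(1) spherical space form of dimension at least two is a sphere. If $V_1$ is the only summand, there is nothing to prove.

Suppose that there are at least two summands, and let $U$ be one of them. In the case of a cone, assume that $\dim U\leq d-2$. Continuing plaques defines the $U$-\emph{leaf} through a point. In a cone, the $U^\perp$-component of the position vector has constant length along a leaf, and we only consider leaves on which it is non-zero. These stay away from the origin. Each leaf is complete and maps to $Y$ by a local isometric embedding, so it is a closed convex subset \cite[II.4.14]{BH}. It is geodesically complete, since it is locally a factor of $Y$. By uniformity of the product neighborhoods, nearby leaves stay at constant distance from each other.

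The points that we have discarded have codimension at least two. So any remaining point of an open chamber can be reached from a base point by a path through open chambers and open panels that avoids them, with $U$ transported along the path. Thus a dense subset of $Y$ is covered by leaves parallel to one leaf $F_U$. The union of all convex subsets parallel to $F_U$ is closed, convex and splits off $F_U$ (see \cite[II.2.12--II.2.15]{BH} and \cite{Leeb}). Hence $Y=F_U\times Z_U$. A summand of dimension $d-1$ is the complement of the only other summand, so it also gives a factor.

The projections to the factors define a map $Y\to\prod_UF_U$. It sends geodesics to constant speed geodesics and is isometric on chambers, so it is an isometric embedding. It is onto, because moving in a leaf changes only one coordinate. Finally, $F_{V_0}$ is locally Euclidean, hence Euclidean.
\end{proof}

By uniqueness of the de Rham decomposition \cite{FL}, in any splitting of $Y$ each member of $\cD$ is tangent to one factor. So the $Y_i$ are the irreducible non-Euclidean factors of $Y$. Such a factor is wild exactly when its class in $\cD$ contains a plane.

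\subsection{Rotations}

For a plane $D$ in a Euclidean space, $\SO(D)$ denotes the group of rotations of $D$ that fix $D^\perp$. We write $P_U$ for the orthogonal projection onto a subspace $U$.

\begin{lem}\label{lem:trans}
Consider a family of planes that spans a Euclidean space $V$ and is connected under non-orthogonality. The closed group generated by the corresponding groups $\SO(D)$ is transitive on the unit sphere of $V$.
\end{lem}

\begin{proof}
We add the planes one at a time. Suppose that a closed subgroup is transitive on the spheres of a subspace $U$ with $\dim U\geq2$ and fixes $U^\perp$. Let $D$ be a plane that is not orthogonal to $U$. On an orbit in $U+D$ of the closed group generated by this subgroup and $\SO(D)$, choose $w=u+z$ with $u\in U$, $z\perp U$ and $|u|$ maximal. It suffices to show that $z=0$. Otherwise $P_Dz\neq0$, and we may replace $u$ by any vector of $U$ of the same length.

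Suppose that we can take $u\perp D$. For $R\in\SO(D)$ we have $P_URw=u+P_U(R-1)P_Dz$, and the two terms are orthogonal. The second one is non-zero for some $R$, which contradicts maximality.

In the remaining case $u\neq0$ and $P_DU=D$. Let $A$ generate $\SO(D)$. The derivative of $|P_Ue^{tA}w|^2$ at $t=0$ is $2\langle u,Az\rangle$. This is non-zero for a suitable $u$, again a contradiction.
\end{proof}

\begin{cor}\label{cor:trans}
Suppose that $X$ is neither a product nor a Euclidean building. Then the groups $\SO(D)$, for the planes $D\in\cD$, generate a group whose closure is transitive on the unit sphere of $Tc$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:CL}, the family $\cD$ contains a plane. By Proposition~\ref{prop:split}, it spans $Tc$ and has a single class. Divide the planes alone into classes under non-orthogonality, and let $U$ be the span of one of them. Let $s$ be the reflection along a line $\ell\in\cD$ that is not orthogonal to $U$. It is a holonomy, so $sU$ is equal or orthogonal to $U$. Since $\dim U\geq2$, we have $sU\cap U\neq0$. Thus $sU=U$ and $\ell\subseteq U$. So every member of $\cD$ lies in $U$ or in $U^\perp$, whence $U=Tc$. Apply Lemma~\ref{lem:trans}.
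\end{proof}

\section{Barycenters and minimality}

This section contains the proof of Theorem~\ref{thm:minimal}. We fix a non-empty closed $\Gamma$-invariant set $K\subseteq\bd X$.

\subsection{A parallel convex body}

For $x$ in an open chamber $c$ and $\xi\in\bd X$, let $u_\xi(x)\in Tc$ be the initial vector of the ray $[x,\xi)$. It depends continuously on $(x,\xi)$. Let $b_\xi$ be a Busemann function of $\xi$. If $B(y,\rho)\subseteq c$ and $y+w\in c$, comparison with the point $y+\rho u_\xi(y)$ gives
\begin{equation}\label{eq:semi}
b_\xi(y+w)\leq b_\xi(y)-\langle u_\xi(y),w\rangle+\frac{|w|^2}{2\rho}.
\end{equation}
As $b_\xi$ is convex, it is differentiable on $c$, with gradient $-u_\xi$. Define
\[h(x,v)=\max_{\xi\in K}\,\langle v,u_\xi(x)\rangle\qquad(v\in Tc).\]
This is the support function of the convex hull of the directions towards $K$. It is continuous and $\Gamma$-invariant. By convexity of Busemann functions,
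\begin{equation}\label{eq:mono}
t\mapsto h(\gamma(t),\gamma'(t))\ \text{ is non-increasing along every geodesic }\gamma,
\end{equation}
where we only consider the times at which $\gamma(t)$ lies in an open chamber.

\begin{prop}\label{prop:parallel}
On each open chamber $c$, the function $h(x,v)=h_c(v)$ does not depend on $x$. The functions $h_c$ are preserved by parallel transport.
\end{prop}

\begin{proof}
Consider the oriented chords of a chamber $c$. By \eqref{eq:mono}, $h$ has a limit $h^+$ at the beginning of a chord and a limit $h^-\leq h^+$ at its end. On the unit vectors based on a panel $\varphi$ of $c$ with unit normal $\nu$, we use the measure $|\langle v,\nu\rangle|\,dx\,dv$. The map sending the beginning of a chord to its end preserves this measure. Let $f(\varphi,c)$ be the integral of $h^+$ over the vectors entering $c$ through $\varphi$, minus the integral of $h^-$ over those leaving $c$ through $\varphi$. Then $\sum_{\varphi\subset c}f(\varphi,c)\geq0$.

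Now let $c_1,\dots,c_d$ be the chambers containing a panel $\varphi$. A chord ending on $\varphi$ in $c_i$ continues as a geodesic into each $c_j$ with $j\neq i$. By \eqref{eq:mono}, its value $h^-$ is at least the value $h^+$ of each continuation. Summing over all pairs $i\neq j$ gives $\sum_{c\supset\varphi}f(\varphi,c)\leq0$. By \eqref{eq:count}, all these inequalities are equalities almost everywhere. Thus $h$ is constant along almost every chord, hence along every chord, and it almost never drops across a panel.

It remains to show that $h(\cdot,v)$ is constant on $c$, for a unit vector $v$. Suppose that $B(x,3\rho)\subseteq c$, and choose $\xi\in K$ realizing the maximum in $h(x+\rho v,v)$. On the segment $[x,x+\rho v]$, the function $\langle v,u_\xi\rangle$ is non-increasing and at most the constant $h(x,v)$, with equality at the end. So it is constant. Let $g\geq0$ be the difference between $b_\xi$ and its affine approximation at $x$. Then $g$ and its gradient vanish at $x+\rho v$. For $|w|\leq\rho$, convexity and \eqref{eq:semi} give
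\[\rho\,\partial_vg(x+w)\leq g(x+w+\rho v)-g(x+w)\leq\frac{|w|^2}{2\rho}.\]
Therefore
\[h(x+w,v)\geq\langle v,u_\xi(x+w)\rangle\geq h(x,v)-\frac{|w|^2}{2\rho^2}.\]
Exchanging the two points shows that $h(\cdot,v)$ has zero derivative.
\end{proof}

\subsection{Ridges}

Let $\sigma$ be a ridge, $c\supset\sigma$ a chamber, and $D\subseteq Tc$ the normal plane of $\sigma$. We say that $h$ is \emph{round} at $\sigma$ if $h_c$ is invariant under $\SO(D)$.

Suppose that $h$ is not round at $\sigma$, and that $L_\sigma$ has a branch point. The holonomies of the star of $\sigma$ form a subgroup $\Delta$ of $\mathrm O(D)$ that preserves $h_c$ and contains a reflection. It is therefore dihedral, of finite order $2m$ with $m\geq1$. Parallel transport defines a map from $L_\sigma$ to the quotient of the unit circle of $D$ by $\Delta$. This quotient is an interval of length $\pi/m$, and branch points are sent to its endpoints. We take the preimages of the endpoints as vertices. Then $L_\sigma$ is a bipartite graph with edges of length $\pi/m$, girth at least $2m$ and degrees at least $2$. Its vertices of degree at least $3$ are the thick panels containing $\sigma$. Distances between vertices will be counted in edges.

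A direction $e\in D$ of a vertex and its opposite $-e$ have the same type if $m$ is even, and different types if $m$ is odd.

\begin{lem}\label{lem:ridge}
Suppose that $\sigma$ has excess and that $h$ is not round at $\sigma$. Then $L_\sigma$ has a branch point, $m$ is odd, and the two types of vertices can be named \emph{points} and \emph{lines} in such a way that the following hold.
\begin{enumerate}
\item Any two points are at distance at most $m-1$, and there are two lines at distance $m+1$.
\item If $e$ is the direction of a point, then $h_c(a+\rho e)\geq h_c(a-\rho e)$ for all $a\in T\sigma$ and $\rho>0$, and the inequality is sometimes strict.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $a$ and $\rho$. For $p\in L_\sigma$ put $g(p)=h_{c'}(a+\rho p)$, where $c'$ is a chamber containing the direction $p$. By Proposition~\ref{prop:parallel}, this is a well-defined continuous function, and $h_{c'}(a-\rho p)=g(p^*)$ whenever $p^*$ is the end of a locally geodesic path of length $\pi$ starting at $p$. Applying \eqref{eq:mono} to geodesics that turn on $\sigma$, we get
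\begin{equation}\label{eq:turn}
g(q)\leq g(p^*)\quad\text{whenever }d(p,q)\geq\pi.
\end{equation}
Since $h$ is not round, $g$ is non-constant for some $(a,\rho)$.

If $L_\sigma$ were a circle, it would have length greater than $2\pi$. Then \eqref{eq:turn} would make $g$ monotone around the circle, hence constant. So $L_\sigma$ has a branch point, and $g$ factors through the quotient interval.

If all vertices were within distance $m$ of each other, the bipartite graph $L_\sigma$ would have diameter $\pi$. So there are vertices $u,w$ at distance $m+1$. On a shortest path between them, let $p$ run through the first edge, so that $p^*$ runs through the last edge. Apply \eqref{eq:turn} to the points $q$ between $p^*$ and $w$. It shows that $g$ is non-decreasing along the quotient interval, starting from the type of $w$. By symmetry the same holds for the type of $u$.

As $g$ is sometimes non-constant, all pairs at distance $m+1$ consist of vertices of one and the same type. In particular $m$ is odd. We call these vertices lines. Both assertions follow.
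\end{proof}

Linear spaces that are not projective planes satisfy (1) with $m=3$, so this situation cannot be excluded by looking at one link. The next lemma is a variant of the de Bruijn--Erd\H os inequality \cite{dBE}. Put $\Phi(d)=d(d-2)$.

\begin{lem}\label{lem:dBE}
Let $m$ be odd. Consider a finite bipartite graph of points and lines, with degrees at least $2$ and girth at least $2m$, in which any two points are at distance at most $m-1$. Then
\[\sum_{\text{points }P}\Phi(\deg P)\geq\sum_{\text{lines }\ell}\Phi(\deg\ell),\]
and the inequality is strict if there are two lines at distance $m+1$.
\end{lem}

\begin{proof}
Let $\ell$ and $P$ be at distance $m$. Each edge at $\ell$ begins a path of length $m$ to $P$. Paths with different first edges have different last edges, because of the girth. Hence $\deg\ell\leq\deg P$. If $P$ is adjacent to a line at distance $m+1$ from $\ell$, then one edge at $P$ is not used, so $\deg\ell<\deg P$.

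Choose an edge uniformly at random, oriented from its line $\ell$ to its point. Continue it by the non-backtracking random walk to a path of length $m$, ending at a point $P$. This path is a geodesic, and each of its edges is uniformly distributed. So $\ell$ and $P$ are distributed proportionally to their degrees. Taking expectations gives $\sum_\ell(\deg\ell)^2\leq\sum_P(\deg P)^2$. In the second situation the inequality is strict, since every geodesic of length $m$ starting at a line has positive probability. Finally, $\sum_\ell\deg\ell=\sum_P\deg P$.
\end{proof}

\subsection{The barycenter}

The function $h$ has a well-defined restriction to the tangent space of each panel $\varphi$.

\begin{Def}
The \emph{barycenter} of $K$ on $\varphi$ is the vector
\[w_\varphi=\int_{\{v\in T\varphi\,:\,|v|=1\}}h(v)\,v\,dv\ \in T\varphi.\]
\end{Def}

Up to a constant, this is the Steiner point of the projection of our convex body to $T\varphi$. The map $\varphi\mapsto w_\varphi$ is $\Gamma$-equivariant.

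\begin{prop}\label{prop:round}
The function $h$ is round at every ridge with excess.
\end{prop}

\begin{proof}
For a ridge $\sigma\subset\varphi$, let $e=e(\sigma,\varphi)\in T\varphi$ be the inner unit normal, and put
\[f(\sigma,\varphi)=\Phi(\deg\varphi)\,\vol(\sigma)\,\langle w_\varphi,e\rangle.\]
A constant vector field has zero flux through the boundary of $\varphi$, so $\sum_{\sigma\subset\varphi}f(\sigma,\varphi)=0$. We now compute $F(\sigma)=\sum_{\varphi\supset\sigma}f(\sigma,\varphi)$. Only thick panels contribute. Writing unit vectors of $T\varphi$ as $a+\rho e$, we have
\[\langle w_\varphi,e\rangle=\int_{\rho>0}\rho\,\big(h(a+\rho e)-h(a-\rho e)\big)\,dv.\]
Thus $F(\sigma)=0$ if $h$ is round at $\sigma$, if $L_\sigma$ is a circle, or if $m$ is even.

In the remaining cases $m$ is odd, and $\langle w_\varphi,e\rangle$ equals a number $\kappa_\sigma$ on one type of vertices and $-\kappa_\sigma$ on the other. Since $\Phi(2)=0$,
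\[F(\sigma)=\vol(\sigma)\,\kappa_\sigma\Big(\sum_P\Phi(\deg P)-\sum_\ell\Phi(\deg\ell)\Big).\]
If $\sigma$ has no excess, Lemma~\ref{lem:dBE} applies with either type as points, so $F(\sigma)=0$. If $\sigma$ has excess, then $\kappa_\sigma>0$ by Lemma~\ref{lem:ridge}, and $F(\sigma)>0$ by Lemma~\ref{lem:dBE}. By \eqref{eq:count}, a weighted sum of the numbers $F(\sigma)$ vanishes. So the last case does not occur.
\end{proof}

\subsection{Minimality}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
By Propositions~\ref{prop:parallel} and~\ref{prop:round} and Corollary~\ref{cor:trans}, the function $h_c$ is constant on the unit sphere. Its maximum is $1$. Hence every unit vector at a point $y$ of an open chamber has the form $u_\xi(y)$ with $\xi\in K$. In particular every segment $[o,y]$ extends to a ray ending in $K$. Letting $y$ converge to an arbitrary point of $\bd X$, we get $K=\bd X$.
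\end{proof}

\section{The Closing Lemma}

Two points $\xi,\eta\in\bd X$ are \emph{dual} if there are $\gamma_j\in\Gamma$ with $\gamma_jo\to\xi$ and $\gamma_j^{-1}o\to\eta$, where $o\in X$ is any base point.

\begin{lem}\label{lem:dual}
If $X$ is neither a product nor a Euclidean building, then any two points of $\bd X$ are dual.
\end{lem}

\begin{proof}
The set of points dual to $\xi$ is closed and $\Gamma$-invariant, and it is non-empty by cocompactness. Apply Theorem~\ref{thm:minimal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
Two points at Tits distance greater than $\pi$ are joined by a rank one geodesic \cite[II.9.21]{BH}. So let $\ell$ be a rank one geodesic. In a product or a Euclidean building of dimension at least two, every line lies in a flat plane. Hence Lemma~\ref{lem:dual} applies, and there are $\gamma_j\in\Gamma$ with $\gamma_j^{\pm1}o\to\ell(\pm\infty)$. By \cite[Lemma~III.3.2]{Bal}, such a sequence eventually consists of rank one isometries.
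\end{proof}

We record a second consequence for later use.

\begin{lem}\label{lem:concat}
Suppose that $X$ is neither a product nor a Euclidean building. Let $s,s'$ be geodesic segments and let $\varepsilon>0$. There is a segment whose initial part is $\varepsilon$-close to $s$ and whose final part, disjoint from the initial one, is $\varepsilon$-close to a $\Gamma$-translate of $s'$.
\end{lem}

\begin{proof}
Extend $s$ forwards to a ray from its origin $x$ to a point $\xi$. Extend $s'$ backwards to a ray from its end $y$ to a point $\eta$. If $\gamma_j$ realize the duality of $\xi$ and $\eta$, then $[x,\gamma_jy]$ works for large $j$.
\end{proof}

\section{Regular segments}\label{sec:regular}

In this section we assume that $X$ is neither a product nor a Euclidean building, and that \emph{every line in $X$ bounds a flat half-plane}. We introduce regular segments, which are analogous to the strongly regular elements of \cite{CLB}.

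\subsection{The rank of a segment}

Let $x,y$ lie in open chambers. The segment $[x,y]$ is divided by points $x_1,\dots,x_m$ into open pieces, lying in open simplices $c_0,\dots,c_m$. Each $x_i$ lies in an open simplex $\sigma_i$, which is a proper face of $c_{i-1}$ and of $c_i$. We call the segment \emph{generic} if, on a neighborhood of $(x,y)$, these simplices do not change and the points $x_i$ vary smoothly. All these data are locally semi-algebraic. So the generic pairs form an open set of full measure \cite{BCR}.

Let $v_i\in Tc_i$ be the direction of the $i$-th piece of a generic segment. Consider the linear system
\begin{equation}\label{eq:lin}
u_0\in Tc_0,\quad u_i\in T\sigma_i\ (1\leq i\leq m),\quad u_{i+1}-u_i\in\R v_i\ (0\leq i<m).
\end{equation}
A solution is determined by $u_0$. Let $J(x,y)\subseteq Tc_0$ be the space of these vectors $u_0$. Its dimension is the \emph{rank} of the segment.

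\begin{lem}\label{lem:cyl}
A generic segment $[x,y]$ lies in the relative interior of a flat convex set $F$ with tangent space $J(x,y)$ at $x$. Every flat parallelogram with side $[x,y]$ lies in $F$ near this side.
\end{lem}

\begin{proof}
Move $x$ and the points $x_i$ by a small solution of \eqref{eq:lin}, keeping the directions $v_i$ and the total length. The result is a geodesic, since tangent cones are constant along open simplices. Two such geodesics bound a quadrilateral with angle sum $2\pi$, which is a flat parallelogram \cite[II.2.11]{BH}. Their union is the set $F$. Conversely, the segments of a flat parallelogram that are parallel and close to $[x,y]$ meet the same simplices and have parallel pieces. So they give solutions of \eqref{eq:lin}.
\end{proof}

Let $k$ be the minimal rank of a generic segment. Our assumption gives $k\geq2$. A generic segment of rank $k$ is called \emph{regular}. Regularity is an open condition, and $J$ varies smoothly among regular segments. A generic segment containing a regular one is regular, and the two have the same set $F$ near the shorter segment.

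\subsection{Flat strips and planes}

Fix a regular segment $[x_0,y_0]$ of length $r$. Choose $\delta>0$ so that all pairs in the closure of $B(x_0,10\delta)\times B(y_0,10\delta)$ are regular. We say that a ray $\beta$ \emph{starts $\varepsilon$-regularly} if, after translation by an element of $\Gamma$, we have $d(\beta(0),x_0)<\varepsilon$ and $d(\beta(r),y_0)<\varepsilon$.

\begin{lem}\label{lem:strip}
Let $\beta$ start $\delta$-regularly. For $u\in J(\beta(0),\beta(r))$ with $|u|\leq\delta$, the rays from the points $\beta(0)+u$ to $\beta(\infty)$ have initial vector $\beta'(0)$. In particular they are pairwise parallel.
\end{lem}

\begin{proof}
Let $z$ be close to $\beta(t)$, where $t$ is large. For $x\in B(\beta(0),2\delta)$, let $v(x)$ be the initial vector of $[x,z]$, and let $y(x)$ be the point at distance $r$ from $x$ on this segment. Then $[x,y(x)]$ is regular. The maps
\[J(x)=J(x,y(x))\quad\text{and}\quad\Psi(x)=x+d(x,z)\,v(x)\]
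are Lipschitz, where $\Psi$ takes values in the affine span of the chamber.

For almost every $z$, the segment $[x,z]$ is generic for almost every $x$. It is then regular, and Lemma~\ref{lem:cyl} shows that $J$ and $\Psi$ are constant on $x+J(x)$ near $x$. Fix a vector $u$ with $|u|\leq\delta$, and consider the Lipschitz vector field $P_{J(x)}u$. Its flow preserves null sets. So $J$ and $\Psi$ are constant along almost every trajectory, and by continuity along all of them. The trajectories are therefore straight lines, and $\Psi(\beta(0)+u)=\Psi(\beta(0))$ for $u\in J(\beta(0))$.

Now let $z\to\beta(t)$ and $t\to\infty$. This gives the first assertion, and the second follows from \cite[II.9.3]{BH}.
\end{proof}

\begin{lem}\label{lem:plane}
Let $\ell$ be a line such that the rays $\ell|_{[t_j,\infty)}$ start $\delta/2$-regularly for a sequence $t_j\to-\infty$. Suppose that $[\ell(0),\ell(t)]$ is regular for some $t>0$, and let $u\in J(\ell(0),\ell(t))$ be a unit vector orthogonal to $\ell$. Then $\ell$ lies in a flat plane tangent to $u$.
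\end{lem}

\begin{proof}
By Lemma~\ref{lem:strip}, the ray $\ell|_{[t_j,\infty)}$ is the axis of a flat cylinder of dimension $k$ and radius $\delta$. By Lemma~\ref{lem:cyl}, its tangent space at $\ell(0)$ is $J(\ell(0),\ell(t))$. Letting $j\to\infty$, we obtain a flat strip $\R\times[-\delta,\delta]$ with axis $\ell$, tangent to $u$.

It suffices to show that any flat strip $\Sigma=\R\times[-\delta,H]$ with $\ell=\R\times\{0\}$ and $H\geq\delta$ can be widened by $\delta$ beyond its upper edge, since the same argument applies on the other side. Fix $T>0$. Extend the segment of $\Sigma$ from $\ell(t_j)$ to $(T,H)$ to a ray $\beta_j$. For large $j$ this ray starts $\delta$-regularly. Its unit normal $\nu$ in $\Sigma$ belongs to $J(\beta_j(0),\beta_j(r))$, by Lemma~\ref{lem:cyl}. So $\beta_j$ is the axis of a flat half-strip $\Sigma_j$ of width $2\delta$, tangent to $\nu$.

By convexity, $\Sigma$ and $\Sigma_j$ share the triangle with vertices $\ell(t_j)\pm\delta\nu$ and $(T,H)$. Let $m_j$ be the point of $\beta_j$ with first coordinate $0$ in $\Sigma$. Consider the segment of $\Sigma$ that runs from $\ell$ to $m_j$ and is perpendicular to $\beta_j$. It continues inside $\Sigma_j$ as a geodesic for a further length $\delta$. Its new end lies on a ray parallel to $\beta_j$.

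Let $j\to\infty$ and then $T\to\infty$, along subsequences. The rays $\beta_j$ converge to $\R\times\{H\}$. We obtain an extension of $\{0\}\times[0,H]$ by length $\delta$, whose end lies on a line parallel to $\ell$. As the parallel set of $\ell$ is a convex product, this widens $\Sigma$.
\end{proof}

\subsection{Turning geodesics}

Suppose that $T_xX=T'\times C(M)$, where $C(M)$ is the Euclidean cone over $M$. We call the germ of $T'\times\{0\}$ a \emph{spine}. A geodesic through $x$ \emph{turns} on the spine if its projection to $C(M)$ is non-constant and its two directions $p,q\in M$ satisfy $d(p,q)>\pi$. All nearby geodesics then turn on the spine as well.

Suppose that such a geodesic lies in the relative interior of a flat convex set $F$. Near $x$, the projection of $F$ to $C(M)$ is an affine map onto a flat convex set. Its image is one-dimensional, for otherwise $p$ and $q$ would be joined by a path of length $\pi$. So $F$ meets the spine in a hyperplane, which we call the \emph{trace} of the spine.

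\begin{prop}\label{prop:slopes}
Suppose that some geodesic turns on a spine $S$. For every $N$, there are a flat plane $\Pi$ and a line in $\Pi$ turning on $N$ translates of $S$ whose traces in $\Pi$ are pairwise non-parallel.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:concat} and a small perturbation, there is a regular segment $s$ that turns on a translate of $S$. Let $\theta(s)$ be the angle between $s$ and the trace of this spine in the flat set $F$ of Lemma~\ref{lem:cyl}. It varies continuously with $s$. Since $k\geq2$, we can rotate $s$ slightly inside $F$ and get regular segments $s_1,\dots,s_N$ with distinct angles $\theta(s_i)$.

Using Lemma~\ref{lem:concat} again, we find a regular segment $s^*$ that contains close approximations of translates of all the $s_i$. In its flat set, the $N$ traces make distinct angles with $s^*$, so they are pairwise non-parallel. This persists under small perturbations of $s^*$.

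Apply Lemma~\ref{lem:concat} infinitely often, with small summable errors, each time adding a copy of $[x_0,y_0]$ at the beginning. In the limit we get a line $\ell$ that satisfies the hypotheses of Lemma~\ref{lem:plane}, with $[\ell(0),\ell(t)]$ close to $s^*$. For $u$ outside finitely many proper subspaces, the $N$ traces meet the plane spanned by $\ell'(0)$ and $u$ in pairwise non-parallel lines. Lemma~\ref{lem:plane} provides $\Pi$.
\end{proof}

\section{Rank rigidity}

We now contradict Proposition~\ref{prop:slopes} in the situations of Theorems~\ref{thm:rank} and~\ref{thm:four}.

\subsection{Maximal wild factors}

Let $\mu$ be the maximal dimension of a wild factor. Consider the pairs $(x,Z)$, where $Z$ is a wild factor of $T_xX$ of dimension $\mu$. Such a pair defines a spine, and $Z$ is also a factor of the tangent cone at every point of this spine.

Conversely, let $(y,Z')$ be such a pair, with $y$ in a conical neighborhood of $x$. The tangent space of $Z'$ lies in that of a wild factor $Z$ of $T_xX$, and they are equal by maximality. It is also orthogonal to the direction from $y$ to $x$, which is tangent to the open simplex containing $y$. Hence $y$ lies on the spine of $(x,Z)$.

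The spines therefore fit together into complete, locally convex sets. By \cite[II.4.14]{BH} these are closed convex subsets of $X$. We call them \emph{strata}. They behave like hyperplanes in a cube complex, and the following Helly property is modeled on that case.

\begin{lem}\label{lem:helly}
A family of pairwise intersecting strata has at most $n/2$ members.
\end{lem}

\begin{proof}
Let $S\neq S'$ be intersecting strata, let $y\in S'$, and let $x$ be the point of $S\cap S'$ nearest to $y$. Write $T_xX=Z\times Z'\times T''$, where $Z$ and $Z'$ are the factors belonging to $S$ and $S'$. The direction of $[x,y]$ lies in $Z\times T''$ and is orthogonal to $T''$. So it lies in $Z$, and $x$ is the projection of $y$ to $S$. Thus the projection to $S$ maps $S'$ into $S\cap S'$.

By induction, finitely many pairwise intersecting strata have a common point. There they correspond to distinct factors, each of dimension at least two.
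\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Suppose that $X$ is neither a product nor a Euclidean building, and that $\Gamma$ has no rank one isometry. By Theorem~\ref{thm:closing}, the assumptions of Section~\ref{sec:regular} hold. By Theorem~\ref{thm:CL} there are wild factors, so by hypothesis some geodesic turns on a stratum.

Take $\Pi$ as in Proposition~\ref{prop:slopes}, with $N>n/2$. Along a stratum, the rank of the projection of $\Pi$ to the transverse factor is locally constant. So each trace extends to a complete line of $\Pi$ inside its stratum. These $N$ lines are pairwise non-parallel, hence they intersect pairwise. This contradicts Lemma~\ref{lem:helly}.
\end{proof}

\subsection{Links of diameter $\pi$}

Let $\alpha,b$ be points at distance $\pi$ in a CAT(1) space. We denote by $\Sigma_\alpha$ the space of directions at $\alpha$, and by $C(\alpha,b)\subseteq\Sigma_\alpha$ the set of initial directions of geodesics from $\alpha$ to $b$. Two such geodesics making an angle less than $\pi$ span a spherical lune. Consequently $C(\alpha,b)$ is convex, the union of these geodesics is the suspension of $C(\alpha,b)$, and the natural bijection $C(\alpha,b)\to C(b,\alpha)$ preserves angles; see \cite{BB99,Lyt}. We also need the following result.

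\begin{thm}[Lytchak \cite{Lyt}]\label{thm:lyt}
Let $L$ be a finite-dimensional, geodesically complete CAT(1) space. Suppose that a non-empty proper closed subset of $L$ contains every point at distance at least $\pi$ from one of its points. Then $L$ is a spherical join or a spherical building.
\end{thm}

\begin{lem}\label{lem:far}
Let $L$ be a link in $X$ of diameter $\pi$, and let $\alpha,b\in L$ be at distance $\pi$. Suppose that the tangent cone of $L$ at $\alpha$ is $\R^j\times C(M)$ with $j\in\{0,1\}$. Let $x,y\in M$ satisfy $d(x,y)>\pi$, and suppose that $a+\rho x\in C(\alpha,b)$, where $a\in\R^j$ and $\rho>0$. Then $C(\alpha,b)$ contains $-a+\rho y$ or a unit vector of $\R^j$.
\end{lem}

\begin{proof}
Let $g$ be a geodesic from $\alpha$ to $b$ with direction $a+\rho x$. Let $p$ be the point at a small distance $\varepsilon$ from $\alpha$ in the direction $-a+\rho y$, and put $q=g(\pi-\varepsilon)$. The path from $p$ through $\alpha$ to $q$ is a geodesic $g_\varepsilon$ of length $\pi$. It turns on the axis $\R^j$, and so do all nearby geodesics.

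Let $\nu$ be the direction at $p$ pointing straight away from the axis. Moving $p$ in this direction cannot increase its distance to $q$. By the first variation inequality, some geodesic $g'$ from $p$ to $q$ makes an angle at most $\pi/2$ with $\nu$. In particular $g'\neq g_\varepsilon$.

If $g'$ and $g_\varepsilon$ make an angle $\pi$ at $p$, then $g'$ leaves $p$ radially away from $\alpha$. Otherwise they span a lune. The geodesics of this lune near $g_\varepsilon$ meet the axis. This forces $j=1$, and the lune is tangent at $p$ to the plane spanned by $\nu$ and the direction of the axis. So the lune contains a geodesic that leaves $p$ parallel to the axis. Letting $\varepsilon\to0$ gives one of the two alternatives.
\end{proof}

\subsection{Dimension four}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Suppose that $X$ is not a product and that $\Gamma$ has no rank one isometry. A Euclidean building without thick panels is a Euclidean space, so $X$ is not a building. By Theorem~\ref{thm:closing}, the assumptions of Section~\ref{sec:regular} hold, and all vertex links have diameter $\pi$. The links of ridges are circles, and the links of edges are connected closed surfaces.

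\smallskip
\emph{Case 1: all edge links have diameter $\pi$.} Suppose that an edge link has a point $\alpha$ of cone angle greater than $2\pi$, and let $b$ be at distance $\pi$ from $\alpha$. By Lemma~\ref{lem:far} with $j=0$, the set $C(\alpha,b)$ contains all directions at distance greater than $\pi$ from any of its elements. So it is the whole circle. Thus every edge link is a round sphere or the suspension of a circle of length greater than $2\pi$.

Let $L$ be a vertex link, and let $A$ be the set of points whose space of directions is not a round sphere. By the previous paragraph, $A$ is a disjoint union of closed geodesics. Let $\alpha\in A$, and let $b$ be at distance $\pi$ from $\alpha$. If $C(\alpha,b)$ contains a direction tangent to $A$, then $b\in A$. Otherwise Lemma~\ref{lem:far} with $j=1$ shows that $C(\alpha,b)$ contains a direction together with an arc of directions opposite to it. The same is then true of $C(b,\alpha)$, and again $b\in A$.

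By Theorem~\ref{thm:lyt}, either $A$ is empty, or $L$ is a join or a building. In each case the cone over $L$ is not a wild factor. A three-dimensional wild factor would be the cone over an edge link, which we have also excluded. So all wild factors are two-dimensional, and Theorem~\ref{thm:rank} gives a contradiction.

\smallskip
\emph{Case 2: some edge link has diameter greater than $\pi$.} Some geodesic turns on this edge. By Proposition~\ref{prop:slopes}, there is a flat plane $\Pi$ containing two non-parallel lines $W,W'$, each of which runs along an edge on which a geodesic of $\Pi$ turns.

Follow $W$ from this edge to a vertex $z$. In the link of $z$, the plane $\Pi$ defines a circle of length $2\pi$ through the two directions $\alpha,b$ of $W$, where $\alpha$ points along our edge. This circle leaves $\alpha$ in directions $x,y$ with $d(x,y)>\pi$. By Lemma~\ref{lem:far} with $j=0$, the set $C(\alpha,b)$ contains neighborhoods of $x$ and of $y$.

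Let $\bar x,\bar y\in C(b,\alpha)$ correspond to $x,y$. By invariance of domain, $C(b,\alpha)$ contains a neighborhood of $\bar y$ in the surface $\Sigma_b$ all of whose points are at distance at least $\pi$ from $\bar x$. Hence $d(\bar x,\bar y)>\pi$. So $\Sigma_b$ is not a suspension, $b$ is the direction of an edge, and geodesics of $\Pi$ turn on this edge as well. By induction, $W$ is a union of such edges, and so is $W'$.

The two lines meet at a vertex $z$. With the notation above, a direction $\alpha'$ of $W'$ is an interior point of the half-circle from $\alpha$ to $b$ with direction $x$. This half-circle lies in the suspension of a neighborhood of $x$. So the connected surface $\Sigma_{\alpha'}$ contains, and hence equals, the suspension of a circle. It therefore has diameter $\pi$. This is impossible, since a geodesic turns on the edge with direction $\alpha'$.
\end{proof}

\end{document}
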